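\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,geometry,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Lavrentiev phenomenon among homeomorphisms]{The Lavrentiev phenomenon among homeomorphisms in three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a smooth, polyconvex, frame-indifferent energy in three dimensions for which all finite-energy deformations with smooth displacement boundary data are bi-H\"older homeomorphisms, and for which the Lavrentiev phenomenon nevertheless occurs. The cause is a homeomorphism of finite energy that cannot be approximated with bounded energy by diffeomorphisms or piecewise affine homeomorphisms. Thus the energy form of the Ball--Evans approximation problem has a negative answer in dimension three.
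\end{abstract}

\maketitle

\section{Introduction}

A homogeneous hyperelastic body with reference configuration $\Omega\subset\RR^3$ stores, under a deformation $y\colon\Omega\to\RR^3$, the energy
\[
E(y):=\int_\Omega W(\nabla y)\,dx .
\]
For polyconvex and coercive $W$, minimizers exist in Sobolev classes \cite{Ba77}. One speaks of a Lavrentiev phenomenon if the minimum lies strictly below the infimum over more regular deformations, for instance Lipschitz ones. The function space then becomes part of the model, and conforming finite elements cannot reach the minimum.

Cavitation is the classical source of such a gap \cite{Ba82}. Ball and Mizel \cite{BM85,Ba02} asked whether there can be a gap when the growth of $W$ forces deformations to be continuous. Foss, Hrusa and Mizel \cite{FHM} found a planar example, with a singularity at a boundary corner whose sides are allowed to slide. Almi, Kr\"omer and Molchanova \cite{AKM} gave examples in two and three dimensions in which two parts of the body cross through a collapsed cross-section. They question whether such states are physical, and suggest working in a closure of homeomorphisms instead. The recent gap of Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMR} for the neo-Hookean energy in $H^1$ comes from a dipole, which again is not a homeomorphism. This leaves the following question.

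\smallskip
\emph{Can the Lavrentiev phenomenon occur when the displacement is prescribed on the whole boundary and every deformation of finite energy is a homeomorphism?}
\smallskip

The same issue underlies the Ball--Evans problem \cite{Ba01,Ba10,He}. One would like minimizing sequences made of diffeomorphisms or piecewise affine homeomorphisms, and approximation of Sobolev homeomorphisms in norm was proposed as the first step. That step was carried out in the plane in \cite{IKO,HP}, and in three dimensions in the recent preprints \cite{OA}. These results do not control an energy that blows up as $\det\nabla y\to0$.

In this paper we answer the question above affirmatively (Theorem~\ref{t:gap}) and show that the second step, approximation in energy, fails in three dimensions (Theorem~\ref{t:approx}). The body is a ball and the boundary datum is a $C^\infty$ diffeomorphism. The density is smooth, polyconvex, frame-indifferent, transversely isotropic, and minimal exactly on $SO(3)$. The obstruction sits at one interior point and involves neither the boundary nor any loss of injectivity. The example uses anisotropy in an essential way. Its isotropic coercivity exponent is any $p\in(2,11/4)$, and continuity comes from stronger growth in two directions.

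One term of $W$ penalizes deviations from the equation
\begin{equation}\label{e:nahm}
\partial_3y=\partial_1y\times\partial_2y ,
\end{equation}
which is linear in the minors of $\nabla y$. It implies that the third component $t$ of $y^{-1}$ is harmonic, as observed by Ward \cite{Wa} for the $SU(\infty)$ Nahm equation. We construct a homeomorphism for which $t$ is asymptotic to a certain Lam\'e polynomial $P$ of degree five. The nodal lines of $P$ on the sphere have sixteen crossings, and the homeomorphism resolves them into a single curve, as in the constructions of Stern and Lewy \cite{BH,Le}. The main point is that the resolution can be chosen so that every harmonic perturbation of $P$ of lower degree, apart from translations and constants, creates a loop in $\{t>c\}$ that links a loop in $\{t<c\}$. A coordinate of a homeomorphism has no such loops. (Linking numbers were used for Sobolev homeomorphisms in \cite{HM}.) An iteration of Campanato type then shows that a competitor of bounded energy can move the singularity but cannot remove it.

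Section~\ref{s:setting} introduces the energy and the polynomial. Section~\ref{s:main} states the main results and reduces them to two propositions, which are proved in Sections~\ref{s:upper} and~\ref{s:lower}.

\section{General setting}\label{s:setting}

\subsection{The energy}
Let $2<p<\frac{11}4$, $q>0$, $s>3$ and $\frac72<\nu<\frac{29}8$, and put $\chi:=29-8\nu>0$. We set $W(F):=+\infty$ if $\det F\le0$. Otherwise $W:=\Psi+W_0$, where
\begin{align*}
\Psi(F)&:=\frac{|Fe_3-Fe_1\times Fe_2|^{10}}{(\det F)^\nu},\\
W_0(F)&:=\frac2p\Big[\Big(\frac{|Fe_1|^2+|Fe_2|^2}2\Big)^p+|Fe_3|^p-2\Big]+\frac{(\det F)^{-q}-1}q\\
&\qquad+\frac3{s-3}\Big[\frac{|\cof F|^s}{3^{s/2}(\det F)^{s-1}}-1\Big].
\end{align*}

\begin{prop}
The density $W$ is polyconvex and is smooth on $\{\det F>0\}$. It satisfies $W(RFR')=W(F)$ for all $R\in SO(3)$ and all rotations $R'$ about $e_3$. Moreover $W\ge0$, with equality exactly on $SO(3)$, and
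\[
|Fe_1|^{2p}+|Fe_2|^{2p}+|Fe_3|^p+|F^{-1}|^s\det F+(\det F)^{-q}\le C\,(W(F)+1).
\]
\end{prop}

\begin{proof}
We have $Fe_1\times Fe_2=(\cof F)e_3$, and $(u,d)\mapsto|u|^m/d^{\,n}$ is convex for $d>0$ when $m\ge n+1\geq1$. This gives polyconvexity. Use $x-1\ge\log x$, Hadamard's inequality and $|\cof F|^2\ge3(\det F)^{4/3}$. The three terms of $W_0$ are then bounded below by $2\log\det F$, $-\log\det F$ and $-\log\det F$, and equality forces orthonormal columns. The rest is immediate.
\end{proof}

The next lemma adapts the invertibility arguments of \cite{Ba81,Sv} to this growth.

\begin{lem}\label{l:inv}
Let $D\subset\RR^3$ be a domain and let $y\in W^{1,p}_\loc(D;\RR^3)$ have locally finite energy. Then $y$ is locally H\"older continuous, with a modulus controlled by its energy.

Suppose in addition that $y$ is injective, or that $D=\RR^3$ and $y$ agrees outside a ball with an orientation preserving diffeomorphism of $\RR^3$. Then $y$ is a homeomorphism onto its image, it pushes $\det\nabla y\,dx$ forward to Lebesgue measure, and $g:=y^{-1}\in W^{1,s}_\loc$ with $\nabla g=(\nabla y)^{-1}\circ g$.
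\end{lem}

\begin{proof}
On boxes with sides $r,r,r^2$, Poincar\'e's inequality bounds the mean oscillation of $y$ by $C(r^{1-2/p}+r^{2-4/p})$. Campanato's criterion gives H\"older continuity.

Since $\frac1{2p}+\frac1{2p}+\frac1p<1$, the minors of the mollifications of $y$ converge in $L^1_\loc$. So the degree formula and Piola's identity pass to the limit. The degree is one, and hence
\[
\int\psi(y)\det\nabla y\,dx=\int\psi\,dz,\qquad
\int x_i\,(\dv u)(y)\det\nabla y\,dx=-\int u(y)\cdot(\cof\nabla y)e_i\,dx
\]
for smooth $\psi,u$ with compact support in $y(D)$. By the first identity and the area formula, $y$ has an a.e.\ defined inverse $g$. By the second, $\nabla g=(\nabla y)^{-1}\circ g$, and this lies in $L^s_\loc$. So $g$ has a continuous representative, and the a.e.\ identity $g\circ y=\mathrm{id}$ holds everywhere.
\end{proof}

Given a ball $\Omega$ and an orientation preserving smooth diffeomorphism $y_0$ of $\RR^3$, the admissible class is
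\[
\cY:=\{y\in W^{1,p}(\Omega;\RR^3):\ \det\nabla y>0\text{ a.e.},\ y=y_0\text{ on }\partial\Omega\}.
\]

\begin{theorem}\label{t:exist}
Every $y\in\cY$ with $E(y)<\infty$ is a homeomorphism of $\overline\Omega$ onto $y_0(\overline\Omega)$, and both $y$ and $y^{-1}$ are H\"older continuous. The minimum of $E$ over $\cY$ is attained.
\end{theorem}

\begin{proof}
Extend $y$ by $y_0$ and apply Lemma~\ref{l:inv}. A minimizing sequence has a uniformly convergent subsequence. Its minors are bounded in $L^{p/2}$, so by their divergence structure they converge weakly to the minors of the limit. Polyconvexity gives lower semicontinuity, as in \cite{Ba77}.
\end{proof}

\subsection{A harmonic polynomial and two trees}
Points of the deformed configuration are denoted by $z$. Let $\alpha:=\frac12(\sqrt{35}+5)$, $\beta:=\frac12(\sqrt{35}-5)$, and
\begin{gather*}
A_1:=\alpha z_1^2-\beta z_2^2-z_3^2,\qquad A_2:=\alpha z_2^2-\beta z_1^2-z_3^2,\\
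U:=z_1^2-z_2^2,\qquad S:=\tfrac52(z_1^2+z_2^2)-z_3^2,\qquad
P:=z_3A_1A_2=z_3\big(S^2-\tfrac{35}4U^2\big).
\end{gather*}
Direct differentiation shows that $P$ is harmonic and that
\begin{equation}\label{e:gradP}
\partial_1P=z_1z_3(10S-35U),\qquad\partial_2P=z_2z_3(10S+35U).
\end{equation}
It is one of Lam\'e's polynomials \cite{Ho}.

On the unit sphere, the zero sets of the three factors cross transversally at sixteen \emph{nodes} $\omega_i$. Each node receives a sign $\sigma_i$ according to the following table, which lists the directions of the nodes.
\[
\begin{array}{c|ccc}
(\epsilon_1,\epsilon_2)&(\epsilon_1,\epsilon_2,\pm\sqrt5)&(\epsilon_1\sqrt\beta,\epsilon_2\sqrt\alpha,0)&(\epsilon_1\sqrt\alpha,\epsilon_2\sqrt\beta,0)\\\hline
(1,1),\ (-1,-1)&+&-&-\\
(-1,1)&+&+&-\\
(1,-1)&-&-&+
\end{array}
\]
The nodal set has $32$ edges and cuts the sphere into $18$ \emph{cells}, which we call positive or negative according to the sign of $P$. There are nine positive cells:
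\begin{itemize}
\item the cell $N$ containing the north pole;
\item four cells $K_1,\dots,K_4$ with $z_3,A_1,A_2>0$, numbered by quadrant;
\item four cells $E_{\pm1},E_{\pm2}$ with $z_3<0$ and $A_1A_2<0$, adjacent to $\pm e_1,\pm e_2$.
\end{itemize}

Each cell $Q$ contains exactly one critical point $\omega_Q$ of $P|_{\mathbb S^2}$, and it is a nondegenerate extremum. Indeed, $z_2\partial_1P-z_1\partial_2P=-70z_1z_2z_3U$, so these points lie on four great circles through the poles. On the circles $U=0$ we have $P=\frac14z_3(5-7z_3^2)^2$. On the circles $z_1z_2=0$ we have $P=-z_3(\beta+(1-\beta)z_3^2)(\alpha-(\alpha+1)z_3^2)$. Each circle thus carries four nondegenerate critical points off the nodal set besides the poles, which are nondegenerate too. This makes $18$ in all.

For each node choose smooth arcs $\gamma_i^\pm$ that cross at $\omega_i$ and join the points $\omega_Q$ of the two adjacent cells of sign $\pm$. Apart from $\omega_i$ they lie in those cells, and they meet the arcs of other nodes only at endpoints. Put
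\[
T^+:=\bigcup_{\sigma_i=+}\gamma_i^+,\qquad T^-:=\bigcup_{\sigma_i=-}\gamma_i^- .
\]
The edges of $T^+$ are
\[
NK_1,\quad NK_2,\quad NK_3,\quad K_2E_2,\quad E_2E_1,\quad E_2E_{-1},\quad E_{-1}E_{-2},\quad E_1K_4 .
\]
So $T^+$ is a tree spanning the positive cells. By planar duality, $T^-$ is a tree spanning the negative cells. The two trees are disjoint.

\section{The Lavrentiev phenomenon among homeomorphisms}\label{s:main}

\begin{theorem}[The Lavrentiev phenomenon occurs]\label{t:gap}
Let $p\in(2,\frac{11}4)$. There is $\nu_0\in(\frac72,\frac{29}8)$ such that the following holds for all $\nu\in(\nu_0,\frac{29}8)$, $q>0$ and $s>3$. For every $K>0$ there is an orientation preserving $C^\infty$ diffeomorphism $y_0$ of $\RR^3$ such that, on the unit ball $\Omega$,
\[
K\Big(1+\min_{y\in\cY}E(y)\Big)<\inf_{y\in\cY\cap W^{1,11/4}}E(y)<\infty .
\]
\end{theorem}

In particular there is a gap between $\cY$ and its Lipschitz elements, although all competitors of finite energy are homeomorphisms.

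\begin{theorem}[Approximation in energy fails]\label{t:approx}
For the same parameters there is a homeomorphism $f$ of $\RR^3$, with $W(\nabla f)\in L^1_\loc$ and locally Lipschitz inverse, that has the following property. If $D$ is a ball centred at the origin and $y_k\in W^{1,11/4}_\loc(D;\RR^3)$ are continuous injective maps with $y_k\to f$ in $L^1(D)$, then
\[
\int_DW(\nabla y_k)\,dx\to+\infty .
\]
\end{theorem}

Both theorems follow from the next two propositions.

\begin{prop}\label{p:upper}
Let $p\in(2,\frac{11}4)$. There are $\nu_0\in(\frac72,\frac{29}8)$ and a homeomorphism $f$ of $\RR^3$ with the following properties. It fixes $0$, is locally bi-Lipschitz away from $0$, and has a locally Lipschitz inverse. We have $W(\nabla f)\in L^1_\loc$ for all $\nu\in(\nu_0,\frac{29}8)$, $q>0$, $s>3$. With $t_f:=(f^{-1})_3$, as $z\to0$ and $r\to0$,
\begin{gather}
t_f(z)=P(z)+o(|z|^5),\qquad|f^{-1}(B(0,r))|=O(r^{11}),\label{e:fa}\\
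\pm t_f(r\omega)>0\quad\text{for all $\omega\in T^\pm$ and all small $r>0$.}\label{e:fb}
\end{gather}
\end{prop}

\begin{prop}\label{p:lower}
Let $f$ be as above and let $D$ be a ball centred at $0$. If continuous injective Sobolev maps $y_k$ converge uniformly to $f$ on $D$ and $\sup_k\int_DW(\nabla y_k)<\infty$, then $y_k\notin W^{1,11/4}(D;\RR^3)$ for all large $k$.
\end{prop}

To obtain smooth boundary data we also use an approximation result of a known type \cite{Va,LT,Ki}. We include the proof, which follows the finiteness method of Carleson used in those papers.

\begin{lem}\label{l:smooth}
Let $D\subset\RR^3$ be bounded and open, and let $f$ be an $L$-bi-Lipschitz embedding of $\overline D$. There is a homeomorphism $\tilde f\colon\overline D\to f(\overline D)$ that equals $f$ on $\partial D$, is a smooth diffeomorphism in $D$, and satisfies $|\nabla\tilde f|+|(\nabla\tilde f)^{-1}|\le L'$, where $L'$ depends only on $L$.
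\end{lem}

\begin{proof}
We use the following fact. Let $I$ be an open cube, $O\Subset I$ open, $Z\subset O$ compact, and $\eps>0$. Then there is $\eps'>0$ such that, whenever $f$ is $L$-bi-Lipschitz on $I$ and $g$ is a smooth embedding of $O$ with $|g-f|<\eps'$, some smooth embedding of $I$ equals $g$ near $Z$ and is $\eps$-close to $f$. Indeed, by \cite{EK}, $f^{-1}\circ g$ extends from a neighbourhood of $Z$ to a homeomorphism of $I$ close to the identity. Compose it with $f$ and approximate by a smooth embedding relative to $Z$, which is possible in dimension three \cite{Mo,Mu}.

Take a dyadic Whitney decomposition of $D$, so fine that $5I\Subset D$ for each of its cubes $I$. Colour the cubes with $1,\dots,n$, where $n$ is absolute, so that the cubes $5I$ of one colour are disjoint. Let $I^l$ be the interior of $(1+2^{-l})I$, and let $D_l$ be the union of the $I^l$ of colour at most $l$. We normalize maps near $I$ by scaling domain and target by its side, centring $I$, and translating the target by an integer vector nearest to the image of the centre under $f$.

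For suitable $\eps_1\ll\dots\ll\eps_n\ll1/L$ we construct $g_l$ on $D_l$ such that each normalized restriction to $D_l\cap4I$ is a smooth embedding, is $\eps_l$-close to $f$, and belongs to a finite family depending only on $L$. Given $g_l$, let $D_l'$ be the union of the $I^{l+1}$ of colour at most $l$. For $I$ of colour $l+1$, the fact above extends $g_l$ from $D_l'\cap3I$ to a smooth embedding of the interior of $5I$ that is close to $f$. The normalized restrictions of $f$ have a finite $\eps_l$-net, so these extensions can be taken from a finite family. Define $g_{l+1}$ by the extensions on the new cubes $I^{l+1}$, and by $g_l$ on $D_l'$. Two nearby points lie in the domain of one embedding, and two distant points are separated because $g_{l+1}$ is close to $f$. This completes the induction.

The map $\tilde f:=g_n$ is injective for the same reason, and finiteness gives the bound $L'$. Since $|\tilde f-f|\le\eps_n\operatorname{dist}(\cdot,\partial D)$, it extends by $f$ to $\partial D$, and by degree theory its image is $f(\overline D)$.
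\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:gap} and~\ref{t:approx}]
By Lemma~\ref{l:inv}, $L^1$ convergence with bounded energy implies locally uniform convergence. So Theorem~\ref{t:approx} follows from Proposition~\ref{p:lower}.

For small $r$, apply Lemma~\ref{l:smooth} to $f$ in a shell around $\partial B(0,r)$, and leave $f$ unchanged elsewhere. Since $L'$ does not depend on the thickness, we can take the shell so thin that the new homeomorphism $f_r$ has energy at most $r$ in it. By the smooth Schoenflies theorem and \cite{Sm}, $f_r|_{\partial B(0,r)}$ extends to an orientation preserving diffeomorphism $y_0$ of $\RR^3$.

Consider the problem on $B(0,r)$ with this datum. Its minimum is at most the energy of $f_r$, which tends to $0$ with $r$. The infimum over $W^{1,11/4}$ is finite, because $y_0$ competes. Suppose that it stays bounded along some sequence $r_k\to0$. Extend competitors of bounded energy by $f_{r_k}$. By Theorem~\ref{t:exist} the extensions are homeomorphisms. They converge uniformly to $f$, belong to $W^{1,11/4}_\loc$, and have bounded energy on the unit ball. This contradicts Proposition~\ref{p:lower}, so the infimum tends to $+\infty$. Finally, replace $y(x)$ by $y(rx)/r$.
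\end{proof}

\section{The singular homeomorphism}\label{s:upper}

In this section we prove Proposition~\ref{p:upper}. The level sets and the gradient lines of $P$ give a chart that solves \eqref{e:nahm}. This chart is singular along some lines, and its domain is not $\RR^2\times\RR$ with its product structure. We repair both defects on thin sets.

Fix a small $\eps_0>0$ and exponents $0<\eta_1\ll\eta_2\ll\eta_3\ll1$, and write $\langle x\rangle_\eta:=\min\{\eps_0,x^\eta\}$. All estimates are made near the origin. In exponents, $C$ denotes an absolute constant.

\subsection*{Step 1: first integrals}
The quadric $A_0:=\sqrt7\,U+z_1^2+z_2^2-6z_3^2$ vanishes at no node, and it satisfies $\nabla P\cdot\nabla A_0=z_3A_0(5\sqrt7\,U-10S)$. By \eqref{e:gradP},
\[
r:=|A_0|\,|z_1|^{(1+1/\sqrt7)/2}\,|z_2|^{(1-1/\sqrt7)/2}
\]
is therefore a first integral of $\nabla P$. It is $3$-homogeneous, and it is smooth and positive near each \emph{node ray} $\RR_+\omega_i$.

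The flux $2$-form of $\nabla P$ is closed and $6$-homogeneous, and its product with $dr$ vanishes. Near each node ray it thus equals $r\,dr\wedge d\vartheta$, where $\vartheta$ is smooth, $0$-homogeneous and zero on the ray. In other words, $\nabla P=r\nabla r\times\nabla\vartheta$.

The Hessian of $P$ at $\omega_i$ is trace-free with kernel $\RR\omega_i$, so $\nabla r$ is parallel to $\omega_i$ there. In a suitable complex coordinate $w$ on $\{r=1\}$ we get $P=c\operatorname{Re}w^2+O(|w|^3)$ and $\vartheta=c'\operatorname{Im}w^2+O(|w|^3)$, with $c,c'\ne0$. Hence
\begin{equation}\label{e:zeta}
\zeta:=\frac{P}{c\,r^{5/3}}+i\,\frac\vartheta{c'}=\psi(w)^2,
\end{equation}
where $\psi$ is bi-Lipschitz near $0$.

\subsection*{Step 2: a flat model}
The cone $\{P=0\}$ consists of $32$ sectors. Extend $r$ from the neighbourhoods of the node rays to a positive $3$-homogeneous function on this cone, smooth on each sector. On each sector the flux measure $|\nabla P|\,d\mathcal H^2$ has the form $r\,dr\,d\vartheta$ with $\vartheta$ $0$-homogeneous. We regard it as a flat sector with polar coordinates $(r,\vartheta)$, oriented by $\nabla P$. The sectors around a cell $Q$ form a flat cone $\Pi_Q$.

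Let $Y$ be the union of the half-spaces $\Pi_Q\times[0,\infty)$ for positive $Q$ and $\Pi_Q\times(-\infty,0]$ for negative $Q$, glued along the sectors at height $0$. We write its points as $(\xi,t)$, with $|\xi|=r$, and compute derivatives in flat coordinates.

Define $\Phi_0(\xi,t)$ as the point where the gradient line of $P$ through $\xi$ meets $\{P=t\}$. If $\xi$ lies on a node ray, we use the separatrix that runs from $\xi$ into the cone over $Q$. If $\xi$ is the apex of $\Pi_Q$, we use the ray $\RR_+\omega_Q$. Near a node ray, $Y$ is the branched double cover of the $(r,\vartheta,t)$-space, and $\Phi_0$ is the inverse of $(r,\vartheta,P)$; this is a homeomorphism by \eqref{e:zeta}. Each cell contains only one critical point, so every other gradient line of the cell can be followed back to $\{P=0\}$.

It follows that $\Phi_0\colon Y\to\RR^3$ is a homeomorphism. It is locally bi-Lipschitz away from the node rays and from the \emph{axes} $\{\xi=0\}$, and $\Phi_0(\lambda^3\xi,\lambda^5t)=\lambda\Phi_0(\xi,t)$. As $\nabla P$ is divergence free, $\Phi_0(\cdot,t)$ carries area to flux measure. Therefore
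\[
\partial_t\Phi_0=\frac{\nabla P}{|\nabla P|^2}=\partial_1\Phi_0\times\partial_2\Phi_0,\qquad\text{and so}\qquad\Psi(\nabla\Phi_0)=0 .
\]

Put $\rho:=|\xi|^{1/3}+|t|^{1/5}$. The shell $\{\lambda\le\rho\le2\lambda\}$ has volume comparable to $\lambda^{11}$, and the \emph{relative volume} of a set is the fraction of this shell that it occupies. For a gradient $F$ at $(\xi,t)$, let $\hat F:=\rho^{-1}F\operatorname{diag}(\rho^3,\rho^3,\rho^5)$. Then
\begin{equation}\label{e:scale}
\Psi(F)=\rho^{-11-\chi}\,\Psi(\hat F).
\end{equation}

\subsection*{Step 3: regularizing the chart}
We change $\Phi_0$ into a map $\Phi$, keeping it outside two families of tubes.

Near a node ray use the coordinates $(r,\zeta)$, with $\zeta$ on the double cover, and let $\theta:=\langle r\rangle_{\eta_1}$. For $|\zeta|\le\theta$ set $\Phi(r,\zeta):=\Phi_0(r,\zeta|\zeta|/\theta)$. By \eqref{e:zeta}, the $w$-coordinate of this point is $\psi^{-1}(\theta^{-1/2}|\zeta|e^{i\arg\zeta/2})$. So $\Phi$ is bi-Lipschitz across the ray. Its normalized gradient stretches the two transversal directions by a factor comparable to $\theta^{-1/2}$, and the radial direction by a factor comparable to $1$. Thus
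\[
|\hat Fe_3|+|\hat Fe_1\times\hat Fe_2|\lesssim\theta^{-1/2},\qquad\det\hat F\approx\theta^{-1},\qquad\Psi(\hat F)\lesssim\theta^{\nu-5}.
\]
The tube has relative volume $\lesssim\theta^2$, and $\nu-3>\frac12$. Its contribution to $\int\Psi$ in the shell is therefore $\lesssim\lambda^{-\chi+3\eta_1/2}$.

Next consider the axis of a positive cell; negative cells are treated in the same way. Write $\Phi_0(\xi,t)=t^{1/5}\Theta(t^{-3/5}\xi)$, and define $Z_\theta$ on the surface $\Theta(\Pi_Q)\subset\{P=1\}$ by $Z_\theta(\Theta(\xi))=\Theta(\theta\xi)$ for $0<\theta\le1$. This is the flow, at time $-\log\theta$, of a smooth vector field which is a time change of the gradient field of $P|_{\mathbb S^2}$. That field has a globally attracting hyperbolic sink, so $DZ_\theta$ is bounded on compact sets, uniformly in $\theta$. The Jacobian of $Z_\theta$ with respect to flux measure is $\theta^2$.

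The map $\Theta$ is a diffeomorphism away from the apex. We can thus choose a bi-Lipschitz map $\Theta_1$ on the unit disc of $\Pi_Q$ with the same image and boundary values as $\Theta$. With $\theta:=\langle t\rangle_{\eta_1}$, set
\[
\Phi(\xi,t):=t^{1/5}Z_\theta\big(\Theta_1(\theta^{-1}t^{-3/5}\xi)\big)\qquad\text{for }|\xi|\le\theta t^{3/5}.
\]
Here $P\circ\Phi=t$, the vector $\hat Fe_3$ is bounded, and $|\hat Fe_1\times\hat Fe_2|\approx\det\hat F\approx1$. So $\Psi(\hat F)\lesssim1$, and the contribution to $\int\Psi$ in the shell is $\lesssim\lambda^{-\chi+10\eta_1}$.

The resulting homeomorphism $\Phi\colon Y\to\RR^3$ is locally bi-Lipschitz away from the origin, and $|\Phi|\approx\rho$. It satisfies
\begin{equation}\label{e:Phi}
|\hat F|+|\hat F^{-1}|\lesssim\rho^{-C\eta_1}.
\end{equation}
Outside the tubes, this follows from \eqref{e:zeta} and from the identity $\Theta(\xi)=Z_{|\xi|}\Theta(\xi/|\xi|)$ for $|\xi|\le1$.

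\subsection*{Step 4: tilting the node rays}
Let $h(r):=r^{5/3}\langle r\rangle_{\eta_2}$ and $\varphi(x):=\max\{0,1-|x|\}$. Fix a small $\vartheta_0>0$. In the four half-spaces meeting at the $i$-th node ray, with $\vartheta$ measured from that ray, replace the height $t$ by
\[
t':=t+\sigma_i\,h(r)\,\varphi(\vartheta/\vartheta_0)\,\varphi\big(t/(2h(r))\big).
\]
Elsewhere put $t':=t$. Then $\frac12\le\partial_tt'\le\frac32$ and $|\nabla_\xi t'|\lesssim h(r)/r$. Let $Y'$ denote $Y$ with the coordinates $(\xi,t')$, and let $V\colon Y'\to Y$ be the change of coordinates. The map $\Phi\circ V$ still satisfies \eqref{e:Phi}. The set where $t'\ne t$ has relative volume $\lesssim\lambda^{3\eta_2}$, so it contributes $\lesssim\lambda^{-\chi+3\eta_2-C\eta_1}$ to $\int\Psi$ in the shell. Summing over dyadic $\lambda$, we obtain
\begin{equation}\label{e:PhiV}
\Psi(\nabla(\Phi\circ V))\in L^1_\loc(Y')\qquad\text{if }\chi<\eta_1\ll\eta_2 .
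\end{equation}

The space $Y'$ consists of $32$ slabs of the form $\text{sector}\times\RR$. Four of their vertical sides lie over the $i$-th node. Above the height $\sigma_ih(r)$ these sides are glued in pairs as in the positive cells, and below it as in the negative cells. The level $\{t'=0\}$ is thus the flat cone $\Pi$ over the boundary of a regular neighbourhood of $T^+$. This boundary is a single circle, because $T^+$ is a tree. Two rays of $\Pi$ lie over each node.

For $t>0$ let $R:=h^{-1}(t)$. The level $\{t'=t\}$ is obtained from $\Pi$ by eight operations, one for each node with $\sigma_i=+$: slit the two rays over the node up to radius $R$, and reglue the sides crosswise. For $t<0$ the same holds with $R:=h^{-1}(|t|)$ and the nodes with $\sigma_i=-$.

\subsection*{Step 5: mapping $\Pi\times\RR$ onto $Y'$}
Fix $t>0$ and perform the eight operations in turn, obtaining surfaces $\Pi=\Sigma_0,\Sigma_1,\dots,\Sigma_8$. Each operation deletes an edge from a forest and so splits one component in two. Hence the two segments of the $l$-th operation start from the same cone point of $\Sigma_{l-1}$.

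Identify the corresponding cone with $\RR^2$ by a map $(r,\vartheta)\mapsto(r/\sqrt{\varpi'(\vartheta)},\varpi(\vartheta))$ that sends the two segments isometrically onto the halves of $[-R,R]\times\{0\}$. This map is bi-Lipschitz and area preserving, and it does not depend on $t$. Let
\[
\theta_l:=\langle t\rangle_{11^{8-l}\eta_3},\qquad\Lambda_l:=R\operatorname{diag}(1,\theta_l),\qquad\mathcal R:=[-2,2]\times[-1,1].
\]
For small $\eps_0$, the thin rectangle $\Lambda_l\mathcal R$ avoids the ends of the earlier slits and is a subset of $\Sigma_{l-1}$.

The operation glues $(x,0^+)$ to $(-x,0^+)$ and $(x,0^-)$ to $(-x,0^-)$ along the slit. This closes the slit up into an arc, and it commutes with $\Lambda_l$. Applied to $\mathcal R$, with slit $[-1,1]\times\{0\}$, it produces a fixed piecewise linear disc $\mathcal R'$ with the same boundary. Choose once and for all a piecewise linear homeomorphism $G_*\colon\mathcal R\to\mathcal R'$ that is the identity on the boundary. Define $G_l\colon\Sigma_{l-1}\to\Sigma_l$ as $\Lambda_lG_*\Lambda_l^{-1}$ on $\Lambda_l\mathcal R$ and as the identity elsewhere. Since $|\Lambda_l^{-1}\partial_t\Lambda_l|\lesssim1/t$, we have
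\[
\det D_\xi G_l\approx1,\qquad|D_\xi G_l|+|(D_\xi G_l)^{-1}|\lesssim\theta_l^{-1},\qquad|\partial_tG_l|\lesssim R/t .
\]

Let $G:=G_8\circ\dots\circ G_1$ on each level $t>0$. Define $G$ in the same way for $t<0$, and as the identity for $t=0$. Then $G\colon\Pi\times\RR\to Y'$ is a level preserving homeomorphism. It is locally bi-Lipschitz away from the origin, and $\det DG\approx1$. Identifying $\Pi$ with $\RR^2$ by an area preserving map as above, which does not change $\Psi$, we define
\[
f:=\Phi\circ V\circ G .
\]

Let $J_l$ be the set of $\xi$ that $G_{l-1}\circ\dots\circ G_1$ sends into $\Lambda_l\mathcal R$. Then $|J_l|\lesssim\theta_lR^2$. Outside these sets $G$ is the identity on the slabs, so that part of $\int\Psi(\nabla f)$ is controlled by \eqref{e:PhiV}. On $\bigcup_lJ_l$ the chain rule gives $|\partial_tG|\lesssim uR/|t|$, where $u:=\sum_l\mathbf 1_{J_l}\prod_{k>l}\theta_k^{-1}\ge1$. By the choice of the $\theta_l$,
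\[
\int u^{10}\,d\xi\lesssim R^2\sum_l\theta_l\prod_{k>l}\theta_k^{-10}\lesssim R^2|t|^{\eta_3}.
\]
On this set $R\lesssim|t|^{3/5-\eta_2}$, and $|t|^{1/5}\le\rho\lesssim|t|^{1/5-\eta_2}$ both before and after applying $G$. For $F=\nabla f$, the bound \eqref{e:Phi} therefore yields
\[
|Fe_3|+|Fe_1\times Fe_2|\lesssim|t|^{-4/5-C\eta_2}u,\qquad\det F\gtrsim|t|^{-8/5+C\eta_2}.
\]
Consequently
\[
\int_{\bigcup_lJ_l}\Psi(\nabla f)\,d\xi\lesssim|t|^{-1-\chi/5+\eta_3-C\eta_2},
\]
which is integrable near $t=0$ if $\chi<\eta_1\ll\eta_2\ll\eta_3$.

\subsection*{Step 6: conclusion}
The estimates above give $|\hat F|+|\hat F^{-1}|\lesssim\rho^{-C\eta_3}$ for $F=\nabla f$. Hence
\begin{gather*}
|Fe_1|+|Fe_2|\lesssim\rho^{-2-C\eta_3},\qquad|Fe_3|\lesssim\rho^{-4-C\eta_3},\\
|F^{-1}|\lesssim\rho^{2-C\eta_3},\qquad\det F\lesssim\rho^{-8-C\eta_3}.
\end{gather*}
Since $4p<11$, we can fix $\eta_3$ so small that $f^{-1}$ is locally Lipschitz and $W_0(\nabla f)\in L^1_\loc$ for all $q$ and $s$. We then fix $\eta_2$ and $\eta_1$, and finally $\nu_0$ with $29-8\nu_0<\eta_1$.

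The volume bound in \eqref{e:fa} holds because $|\Phi|\approx\rho$ and the Jacobians of $V$ and $G$ are comparable to $1$. Next, $t_f\circ\Phi=t'$ on $Y$, and $|t'-t|+|P\circ\Phi-t|=o(\rho^5)$. This gives the first part of \eqref{e:fa}.

Finally let $\sigma_i=+$. On the preimage under $\Phi$ of the cone over $\gamma_i^+$ we have $t\ge0$, with equality only on the $i$-th node ray. Near the origin, this preimage avoids the sets where the other nodes modify the height. So $t'\ge t$ on it, with strict inequality on the ray. The case $\sigma_i=-$ is symmetric, and \eqref{e:fb} follows.\qed

\section{The singularity cannot be removed}\label{s:lower}

We need two lemmas before proving Proposition~\ref{p:lower}. The first one explains the choice of the signs $\sigma_i$.

\begin{lem}\label{l:alg}
Let $h$ be a homogeneous harmonic polynomial of degree $k\in\{1,2,3,4\}$ with $\sigma_ih(\omega_i)\ge0$ for all $i$. If $k=4$, then $h=b\cdot\nabla P$ for some $b\in\RR^3$. If $k=3$, then $h$ is a multiple of $z_3U$. If $k\le2$, then $h=0$.
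\end{lem}

\begin{proof}
Write $h=h'+h''$, with $h'$ even and $h''$ odd in $z_3$. The signs are invariant under $z_3\mapsto-z_3$, so $h'$ satisfies the same inequalities. We have $h'=u-\frac12z_3^2\Delta u+\frac1{24}z_3^4\Delta^2u$ for a form $u(z_1,z_2)$ of degree $k$. Thus
\[
h'(\epsilon_1,\epsilon_2,\pm\sqrt5)=\mathcal Lu(\epsilon_1,\epsilon_2),\qquad\mathcal L:=1-\tfrac52\Delta+\tfrac{25}{24}\Delta^2 .
\]
Let $N_\pm:=\sqrt{5/2}\,(z_1^2+z_2^2)\pm\sqrt{35}\,z_1z_2$. The zero lines of $N_-$ pass through the equatorial nodes of the first and third quadrants. Those of $N_+$ pass through the other equatorial nodes. Moreover $N_+N_-=-\partial_3P|_{z_3=0}$.

\emph{Let $k$ be odd.} Antipodal nodes in the first and third quadrants have equal signs, so $h'$ vanishes at them. Hence $N_-$ divides $u$, and $\mathcal Lu(1,1)=0$. For $k=1$ this gives $u=0$. For $k=3$ write $u=N_-\,(c_1(z_1-z_2)+c_2(z_1+z_2))$. Then
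\[
0=\mathcal Lu(1,1)=c_2\big(8\sqrt{35}-36\sqrt{5/2}\big),
\]
so $c_2=0$. The form $N_-\,(z_1-z_2)$ is positive at both equatorial nodes of the fourth quadrant, whose signs differ. So $c_1=0$.

\emph{Let $k$ be even.} Antipodal nodes in the second and fourth quadrants have opposite signs, so $h'$ vanishes at them. Hence $N_+$ divides $u$, and $\mathcal Lu(1,-1)=0$. For $k=2$ we get $u=0$, because $\mathcal LN_+(1,-1)=-8\sqrt{5/2}-\sqrt{35}$. For $k=4$ write $u=N_+(c_1N_-+c_2U+c_3z_1z_2)$. The first term corresponds to $-c_1\partial_3P$, which vanishes at all nodes. The second is odd under $(z_1,z_2)\mapsto(-z_2,-z_1)$. Therefore
\[
0=\mathcal Lu(1,-1)=c_3\big(28\sqrt{5/2}-\tfrac23\sqrt{35}\big),
\]
so $c_3=0$. The form $N_+U$ has opposite signs at the two equatorial nodes of the first quadrant, whose signs agree. So $c_2=0$.

In every case $h'$ has the asserted form and vanishes at all nodes. Then $h''$ satisfies the inequalities, and being odd in $z_3$, it vanishes at all nodes too. Write $h''=z_3u-\frac16z_3^3\Delta u$ with $u$ of degree $k-1$. The condition reads $(u-\frac56\Delta u)(\epsilon_1,\epsilon_2)=0$ for all $\epsilon_1,\epsilon_2=\pm1$. For $k\le2$ it forces $u=0$, and for $k=3$ it forces $u\in\RR U$. For $k=4$ it imposes two independent conditions on a four-dimensional space, so $h''$ lies in the span of $\partial_1P$ and $\partial_2P$.
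\end{proof}

Let $H$ be a harmonic polynomial with $\deg(H-P)\le4$. Let $R\ge2$ and $c\in\RR$ be such that $\pm(H(R\omega_Q)-c)>0$ for every cell $Q$ of sign $\pm$. A \emph{$\pm$-loop} is a closed curve made of finitely many pieces of the following kinds:
\begin{itemize}
\item smooth arcs in $\{|z|\le R,\ \pm(H-c)>0\}$;
\item segments $\{\tau\omega_Q:R\le\tau\le2R\}$, with $Q$ of sign $\pm$;
\item edges of the tree $2R\,T^\pm$.
\end{itemize}
We call $H$ \emph{unlinked} if, for all such $R$ and $c$, every $+$-loop has linking number zero with every $-$-loop.

\begin{lem}\label{l:rigid}
If $H$ is unlinked, then $H=P(\cdot-b)+\mathrm{const}$ for some $b\in\RR^3$.
\end{lem}

\begin{proof}
For large $R$, the restriction of $H$ to $\partial B(0,R)$ has a nondegenerate saddle near $R\omega_i$, with value $m_i(R)=O(R^4)$. By the Morse lemma there are arcs $\gamma_i^\pm(R)$ through this saddle on which $\pm(H-m_i(R))>0$ except at the saddle itself. We can take them within $o(R)$ of $R\gamma_i^\pm$ and with the same endpoints. We claim that
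\begin{equation}\label{e:mono}
\sigma_i\big(m_i(2R)-m_i(R)\big)\ge0\qquad\text{for large }R.
\end{equation}
Suppose that $\sigma_i=+$ and $m_i(R)>c>m_i(2R)$; the other case is symmetric. We use the definition above with radius $3R$. Form a $+$-loop from $\gamma_i^+(R)$, two radial segments and $6R\gamma_i^+$. Form a $-$-loop from $\gamma_i^-(2R)$, two radial segments and a path in $6R\,T^-$. Up to displacements of size $o(R)$, the first loop bounds the strip $\{\tau\omega:R\le\tau\le6R,\ \omega\in\gamma_i^+\}$. The second loop crosses this strip exactly once, at $2R\omega_i$, because $T^-$ misses $\gamma_i^+$. So the loops are linked, which proves \eqref{e:mono}.

Now consider the harmonic polynomials
\[
P_\eps:=z_3(A_1-\eps)(A_2+\eps)=P+\sqrt{35}\,\eps\,z_3U-\eps^2z_3 .
\]
For $P_\eps(\cdot-b)$ all the saddle values above vanish, since the saddles are crossings of nodal lines. Suppose that $H-P_\eps(\cdot-b)$ has degree $k\in\{1,\dots,4\}$ and leading part $h$. By first-order perturbation of a nondegenerate critical value, $m_i(R)=R^k(h(\omega_i)+o(1))$. Then \eqref{e:mono} gives $\sigma_ih(\omega_i)\ge0$ for all $i$, and Lemma~\ref{l:alg} applies. We can thus choose $b$ to remove the terms of degree four, and then $\eps$ to remove those of degree three. No terms of degree two or one remain. Up to a constant, which we discard, $H=P_\eps(\cdot-b)$.

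It remains to show that $\eps=0$. If $\eps>0$, let $\mathcal C$ be the curve $\{z_3=0,\ A_1=\eps,\ z_1>0\}$, translated by $b$. If $\eps<0$, use $\{z_3=0,\ A_2=-\eps,\ z_2>0\}$ instead. Since $A_1+A_2=5|z|^2$ when $z_3=0$, the third factor of $H$ is positive on $\mathcal C$. So two sheets of $\{H=0\}$ cross transversally along $\mathcal C$. By the table, the ends of $\mathcal C$ are asymptotic to two nodes $\omega_i,\omega_{i'}$ with $\sigma_i=\sigma_{i'}=-$.

For large $R$ take a thin band in $\overline B(0,R)$ with core $\mathcal C\cap\overline B(0,R)$, with ends on $\gamma_i^-(R)$ and $\gamma_{i'}^-(R)$, and on which $H<0$ off the core. Attach to it almost radial strips from these two arcs to $2R\gamma_i^-$ and $2R\gamma_{i'}^-$. The boundary of the resulting surface is a $-$-loop for all $c<0$ close to $0$.

Next take a short arc that crosses the band at a point of $\mathcal C$ and otherwise lies in $\{H>0\}$. By the maximum principle, both of its ends can be continued in $\{H>0\}$ to $\partial B(0,R)$. From there they can be continued in $\{H>0\}\cap\partial B(0,R)$ to points $R\omega_Q$. Close the curve through $2R\,T^+$. This $+$-loop meets the surface exactly once, because $T^+$ misses $\gamma_i^-\cup\gamma_{i'}^-$. The two loops are linked, a contradiction.
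\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Passing to a subsequence, suppose that every $y_k$ belongs to $W^{1,11/4}$. Fix a small $r_*>0$ with $\overline B(0,4r_*)\subset f(D)$. For large $k$ the inverse $g:=y_k^{-1}$ is defined on this ball, and it converges there uniformly to $f^{-1}$. We omit the index $k$ where possible.

\smallskip
\emph{Step 1: the equation.} Put
\[
t:=g_3,\qquad j:=\nabla g_1\times\nabla g_2,\qquad\delta:=\det\nabla g,\qquad v:=j-\nabla t .
\]
With $F=\nabla y_k\circ g$ we have $\delta=1/\det F$, $j=\delta Fe_3$ and $\nabla t=\delta\,Fe_1\times Fe_2$. By Lemma~\ref{l:inv},
\[
\dv j=0,\qquad\delta=\dv(tj),\qquad\Delta t=-\dv v,\qquad\int|v|^{10}\delta^{\nu-9}\,dz\le\int_D\Psi(\nabla y_k)\,dx\le C.
\]
Let $a:=10/(10-\nu)\in(\frac32,2)$. For a ball $B$ of radius $\rho$ define
\[
\|u\|_B:=\rho^{-4}\Big(\fint_B|u|^a\Big)^{1/a},\qquad\mu(B):=\rho^{-8}\fint_B\delta,\qquad X(B):=\min_H\|\nabla t-\nabla H\|_B ,
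\]
where $H$ ranges over harmonic polynomials of degree at most five. H\"older's inequality gives
\begin{equation}\label{e:v}
\|v\|_B\le C\rho^{\chi/10}\mu(B)^{(9-\nu)/10}.
\end{equation}

Let $\bar t$ be the harmonic function in $B=B(z,\rho)$ with the boundary values of $t$. The Calder\'on--Zygmund estimate gives $\|\nabla t-\nabla\bar t\|_B\le C\|v\|_B$. Let $B'=B(z',\lambda\rho)$ with $|z'-z|\le\rho/4$ and $\lambda\le\frac14$. Comparing $\bar t$ with its Taylor polynomial of degree five at $z'$, we get $X(B')\le C\lambda X(B)+C_\lambda\|v\|_B$. We fix $\lambda$ so that
\begin{equation}\label{e:decay}
X(B')\le\tfrac12X(B)+C\|v\|_B .
\end{equation}

\smallskip
\emph{Step 2: chains of good balls.} We have $\int_B\delta=|g(B)|$. By \eqref{e:fa} we can therefore fix $M>\fint_{B(0,1)}|\nabla P|^2$ such that $\limsup_k\mu(B(0,r))<M$ for all $r\le r_*$. Let $\eta>0$ be a small constant, independent of $k$. Call $B=B(z,\rho)$ \emph{good} if
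\[
\|\nabla t-\nabla P(\cdot-z)\|_B\le\eta\qquad\text{and}\qquad\mu(B)\le M .
\]
A \emph{chain} is a sequence of good balls $B_l=B(z^l,\rho_l)$, $l=0,1,\dots$, with $\rho_l=\lambda^l\rho_0$, $z^0=0$ and $|z^{l+1}-z^l|\le\sqrt\eta\,\rho_l$.

No chain is infinite. Otherwise, for large $l$, goodness and \eqref{e:v} would give $\int_{B_l}|j|\gtrsim\rho_l^7$ and $|g(B_l)|=\int_{B_l}\delta\lesssim\rho_l^{11}$. By H\"older's inequality,
\[
\int_{g(B_l)}|\partial_3y_k|^{11/4}dx=\int_{B_l}|j|^{11/4}\delta^{-7/4}dz\ge\Big(\int_{B_l}|j|\Big)^{11/4}\Big(\int_{B_l}\delta\Big)^{-7/4}\gtrsim1 .
\]
As $|g(B_l)|\to0$, this contradicts $y_k\in W^{1,11/4}$.

On the other hand, apply the interior estimate to $\Delta(t-P)=-\dv v$ in $B(0,2r)$. Together with \eqref{e:v} and \eqref{e:fa}, it gives
\[
\limsup_k\|\nabla t-\nabla P\|_{B(0,r)}\le Cr^{-5}\sup_{B(0,2r)}|t_f-P|+Cr^{\chi/10}\to0\qquad\text{as }r\to0.
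\]
We can therefore choose $r_n\to0$ and indices $k=k_n$ such that
\begin{equation}\label{e:start}
\|\nabla t-\nabla P\|_{B(0,r_n)}\to0,\qquad\sup|t-t_f|=o(r_n^5),
\end{equation}
and such that the balls $B(0,\lambda^lr_n)$, $0\le l\le n$, are good. Extend this chain to a chain $B_0,\dots,B_L$ that cannot be extended further. Here $L=L_n\ge n$. We will show that it can be extended after all.

\smallskip
\emph{Step 3: blow-up at the last ball.} By \eqref{e:v}, \eqref{e:decay} and \eqref{e:start},
\begin{equation}\label{e:sum}
\sum_{l=0}^LX(B_l)\le2X(B_0)+Cr_n^{\chi/10}\to0 .
\end{equation}
Let $H_l$ attain the minimum in $X(B_l)$. Then $\|\nabla H_{l+1}-\nabla H_l\|_{B_{l+1}}\le C(X(B_l)+X(B_{l+1}))$. The part of degree five of a polynomial does not depend on the centre. Summing over $l$, we see that the part of degree five of $H_L$ tends to $P$.

Let $c_n$ be the mean of $t$ over $B_L$, and put
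\[
t_n(w):=\rho_L^{-5}\big(t(z^L+\rho_Lw)-c_n\big).
\]
Rescale $j$ and $\delta$ in the same way, with factors $\rho_L^{-4}$ and $\rho_L^{-8}$, to obtain $j_n$ and $\delta_n$. Since $B_L$ is good, the rescaled gradients of $H_L$ are bounded. For each fixed $l$, the rescaled ball $B_{L-l}$ contains $B(0,\lambda^{-l}/2)$, and the rescaled gradients of $H_{L-l}$ and $H_L$ differ by $o(1)$. So along a subsequence
\[
t_n\to H\quad\text{in }W^{1,a}_\loc(\RR^3),\qquad j_n\to\nabla H\quad\text{in }L^a_\loc(\RR^3),
\]
where $H$ is a harmonic polynomial with $\deg(H-P)\le4$. Because $a>\frac32$, Sobolev's embedding gives $t_nj_n\to H\nabla H$ in $L^1_\loc$. The nonnegative functions $\delta_n=\dv(t_nj_n)$ therefore converge to $|\nabla H|^2$ as measures.

We also need an estimate at intermediate scales. On the annulus $\lambda^{1-l}/2<|w|\le\lambda^{-l}/2$, where $1\le l\le L$, let $u_n$ be the rescaling of $\nabla t-\nabla H_{L-l}$. Set $u_n:=0$ elsewhere. We have $|z^L-z^{L-l}|\le2\sqrt\eta\,\rho_{L-l}$. Goodness of the balls and \eqref{e:sum} then give
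\begin{equation}\label{e:mid}
|\nabla t_n-\nabla P|\le C\sqrt\eta\,|w|^4+|u_n|\quad\text{for }1\le|w|\le\tfrac12\lambda^{-L},\qquad\int|u_n|\,|w|^{-7}dw\to0 .
\end{equation}
We take $\eta$ so small that $C\sqrt\eta<\frac14\min_Q|P(\omega_Q)|$.

\smallskip
\emph{Step 4: $H$ is unlinked.} Let $\Gamma^\pm$ be $\pm$-loops for some $R$ and $c$. We may assume that they avoid the origin. Let $\Gamma_n^\pm$ be obtained by prolonging the radial segments, so that the edges of the trees lie at radius $r_*/\rho_L$ instead of $2R$. This does not change the linking number.

Average over the similarities $\mathcal Sw=\kappa Ow$, with $\kappa>0$ and $O\in SO(3)$, in a small neighbourhood of the identity. By Fubini's theorem we find a subsequence and one such $\mathcal S$ with the following properties. The functions $t_n$ are absolutely continuous on the curves $\mathcal S\Gamma_n^\pm$, they converge uniformly to $H$ on $\mathcal S\Gamma^\pm$, and
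\[
\int_1^\infty|u_n(\tau O\omega_Q)|\,\tau^{-5}d\tau\to0\qquad\text{for every cell }Q .
\]
We claim that, for large $n$,
\begin{equation}\label{e:sign}
\pm(t_n-c)>0\qquad\text{on }\mathcal S\Gamma_n^\pm .
\end{equation}
We check this for the upper sign. On the inner arcs it follows from uniform convergence.

Consider a radial segment, with direction $\omega=O\omega_Q$. Then $P(\omega)\ge\frac12P(\omega_Q)$. For $\kappa R\le\tau\le\lambda^{-L}/2$, integration of \eqref{e:mid} yields
\[
t_n(\tau\omega)-c\ge t_n(\kappa R\omega)-c+\tfrac14P(\omega_Q)\big(\tau^5-(\kappa R)^5\big)-o(1)\,\tau^5 .
\]
The right-hand side is positive for large $n$, uniformly in $\tau$, since $t_n(\kappa R\omega)-c$ has a positive limit.

For the rest of the curve we return to the variable $z$. The first $n+1$ balls of the chain are centred at $0$, so $B_L\subset B(0,2\lambda^nr_n)$. Thus $z^L=o(r_n)$, and by \eqref{e:start} the level $c_n':=c_n+\rho_L^5c$ is $o(r_n^5)$. The remaining parts of the segments are at distance at least $r_n/2$ from $z^L$. On them $t_f\gtrsim r_n^5$ by \eqref{e:fa}, provided that $r_*$ was chosen small. On $z^L+\mathcal S(r_*T^+)$ the function $t_f$ is bounded below by a positive constant, by \eqref{e:fb}. In both cases \eqref{e:start} gives $t>c_n'$. This proves \eqref{e:sign}.

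By \eqref{e:sign}, $g$ maps the two curves $z^L+\rho_L\mathcal S\Gamma_n^\pm$ into the disjoint convex sets $D\cap\{\pm(x_3-c_n')>0\}$. Contract the image of the first curve within its convex set, and apply the injective map $y_k$. This contracts the first curve in the complement of the second. So the linking number of $\Gamma^+$ and $\Gamma^-$ is zero.

\smallskip
\emph{Step 5: conclusion.} By Lemma~\ref{l:rigid}, $H=P(\cdot-b)+\mathrm{const}$. Goodness of $B_L$ gives $\|\nabla H-\nabla P\|_{B(0,1)}\le\eta$. The part of degree four of $H-P$ is $-b\cdot\nabla P$, and the derivatives of $P$ are linearly independent. Hence $|b|\le C\eta\le\sqrt\eta$ if $\eta$ is small.

Let $B':=B(z^L+\rho_Lb,\lambda\rho_L)$. By Step 3,
\[
\|\nabla t-\nabla P(\cdot-z^L-\rho_Lb)\|_{B'}\to0,\qquad\mu(B')\to\fint_{B(0,1)}|\nabla P|^2<M .
\]
So $B'$ is good for large $n$, and it extends the chain. This contradiction completes the proof.
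\end{proof}

\begin{rem}
The proofs depend only on the growth of $W$. The gap and the failure of approximation persist for every Borel density $\widetilde W$ with $cW-C\le\widetilde W\le C(W+1)$.
\end{rem}

\begin{rem}
The density $W^*(F):=W(F^{-1})\det F$ is polyconvex and isotropic, though not frame-indifferent. It satisfies $W^*(F)\ge c|F|^s-C$, where $s>3$ is arbitrary. By Theorem~\ref{t:approx}, the Lipschitz homeomorphism $f^{-1}$ has finite $W^*$-energy but is not a uniform limit, near the origin, of diffeomorphisms with bounded $W^*$-energy.
\end{rem}

\begin{rem}
The exponent $\frac{11}4$ is dictated by the degree of $P$, and the direction $e_3$ enters through \eqref{e:nahm}. Our method does not decide whether a gap among homeomorphisms can occur in the pure displacement problem for a density that is both frame-indifferent and isotropic, or for a frame-indifferent density with $W(F)\ge c|F|^p-C$ and $p>3$.
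\end{rem}

\begin{thebibliography}{99}

\bibitem{AKM} S.~Almi, S.~Kr\"omer, and A.~Molchanova. A new example for the Lavrentiev phenomenon in nonlinear elasticity. arXiv:2309.08288, 2023.

\bibitem{Ba77} J.~M. Ball. Convexity conditions and existence theorems in nonlinear elasticity. \emph{Arch. Rational Mech. Anal.}, 63:337--403, 1977.

\bibitem{Ba81} J.~M. Ball. Global invertibility of Sobolev functions and the interpenetration of matter. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 88:315--328, 1981.

\bibitem{Ba82} J.~M. Ball. Discontinuous equilibrium solutions and cavitation in nonlinear elasticity. \emph{Philos. Trans. Roy. Soc. London Ser. A}, 306:557--611, 1982.

\bibitem{Ba01} J.~M. Ball. Singularities and computation of minimizers for variational problems. In \emph{Foundations of Computational Mathematics}, pages 1--20. Cambridge Univ. Press, 2001.

\bibitem{Ba02} J.~M. Ball. Some open problems in elasticity. In \emph{Geometry, Mechanics, and Dynamics}, pages 3--59. Springer, 2002.

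\bibitem{Ba10} J.~M. Ball. Progress and puzzles in nonlinear elasticity. In \emph{Poly-, Quasi- and Rank-One Convexity in Applied Mechanics}, pages 1--15. Springer, 2010.

\bibitem{BM85} J.~M. Ball and V.~J. Mizel. One-dimensional variational problems whose minimizers do not satisfy the Euler--Lagrange equation. \emph{Arch. Rational Mech. Anal.}, 90:325--388, 1985.

\bibitem{BHMR} M.~Barchiesi, D.~Henao, C.~Mora-Corral, and R.~Rodiac. A Lavrentiev phenomenon in the neo-Hookean model. arXiv:2603.22873, 2026.

\bibitem{BH} P.~B\'erard and B.~Helffer. A.~Stern's analysis of the nodal sets of some families of spherical harmonics revisited. arXiv:1407.5564, 2014.

\bibitem{EK} R.~D. Edwards and R.~C. Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math.}, 93:63--88, 1971.

\bibitem{FHM} M.~Foss, W.~J. Hrusa, and V.~J. Mizel. The Lavrentiev gap phenomenon in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.}, 167:337--365, 2003.

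\bibitem{He} S.~Hencl. Ball--Evans approximation problem: recent progress and open problems. arXiv:2502.01336, 2025.

\bibitem{HM} S.~Hencl and J.~Mal\'y. Jacobians of Sobolev homeomorphisms. \emph{Calc. Var. Partial Differential Equations}, 38:233--242, 2010.

\bibitem{HP} S.~Hencl and A.~Pratelli. Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms. \emph{J. Eur. Math. Soc.}, 20:597--656, 2018.

\bibitem{Ho} E.~W. Hobson. \emph{The Theory of Spherical and Ellipsoidal Harmonics}. Cambridge Univ. Press, 1931.

\bibitem{IKO} T.~Iwaniec, L.~V. Kovalev, and J.~Onninen. Diffeomorphic approximation of Sobolev homeomorphisms. \emph{Arch. Ration. Mech. Anal.}, 201:1047--1067, 2011.

\bibitem{Ki} M.~Kiikka. Diffeomorphic approximation of quasiconformal and quasisymmetric homeomorphisms. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 8:251--256, 1983.

\bibitem{Le} H.~Lewy. On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere. \emph{Comm. Partial Differential Equations}, 2:1233--1244, 1977.

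\bibitem{LT} J.~Luukkainen and P.~Tukia. Quasisymmetric and Lipschitz approximation of embeddings. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 6:343--367, 1981.

\bibitem{Mo} E.~E. Moise. \emph{Geometric Topology in Dimensions 2 and 3}. Springer, 1977.

\bibitem{Mu} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.}, 72:521--554, 1960.

\bibitem{OA} OpenAI. Strong diffeomorphic approximation in three dimensions for $1\le p\le2$; Strong diffeomorphic approximation in three dimensions for $p>2$. Preprints, github.com/openai/math, September 2026.

\bibitem{Sm} S.~Smale. Diffeomorphisms of the 2-sphere. \emph{Proc. Amer. Math. Soc.}, 10:621--626, 1959.

\bibitem{Sv} V.~\v{S}ver\'ak. Regularity properties of deformations with finite energy. \emph{Arch. Rational Mech. Anal.}, 100:105--127, 1988.

\bibitem{Va} J.~V\"ais\"al\"a. Piecewise linear approximation of lipeomorphisms. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 3:377--383, 1977.

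\bibitem{Wa} R.~S. Ward. Linearization of the $SU(\infty)$ Nahm equations. \emph{Phys. Lett. B}, 234:81--84, 1990.

\end{thebibliography}

\end{document}
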